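\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\afont}{\mathbf{A}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\cc}{\mathbf{c}}
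\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\ddr}{\mathrm{D}_{\mathrm{dR}}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}

\title[Hecke $L$-values at all primes]{The $p$-adic interpolation of Hecke $L$-values at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We interpolate the critical Hecke $L$-values of a totally imaginary number field over the whole Iwasawa algebra, at an arbitrary prime $p$. The interpolating object is an integral alternating form on semi-local Iwasawa cohomology, of the shape predicted by Kato and Perrin-Riou. The main step is an explicit reciprocity law for $p$-divisible groups with complex multiplication of any dimension. We deduce a non-vanishing theorem for central $L$-values in cyclotomic towers.
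\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

Katz introduced Galois measures in \cite{Kat77} in order to interpolate Hecke $L$-values at a supersingular prime. In this paper we carry out such an interpolation for every totally imaginary field $F$, every prime $p$, and all critical infinity types.

At an ordinary prime, the critical values are interpolated by a measure. This is due to Katz \cite{Kat78} for CM fields and to Kings and Sprang \cite{KS25} in general. Much less is known at the other primes. If $F$ is imaginary quadratic, the theory of Galois measures, established in \cite{AB24} and \cite{Ber25}, gives a function of one variable (see also \cite{ST01} and \cite{GHH25}, and \cite{AI24} for a locally analytic function of two variables). For general $F$ and unramified $p$, Kings and Sprang \cite{KS26} recently constructed a rigid analytic function on a subvariety of weight space. It interpolates the characters whose infinity type is supported on a CM type, and they point out that families in which the other weights also vary seem to be beyond their method.

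For imaginary quadratic fields there is a finer object. Elliptic units give an integral class in Iwasawa cohomology whose dual exponentials are the critical values (\S 15 of \cite{Kato04}). If $[F:\QQ]=2g$, the conjectures of \cite{Kato93} and \cite{PR95} predict a similar element in the $g$-th exterior power of Iwasawa cohomology; see \cite{Buy18} for a formulation in terms of Rubin--Stark elements. By local duality, its image at $p$ would be an alternating form in $g$ local cohomology classes. We construct such a form unconditionally. Here is the notation needed for the statement.

\subsection*{Hecke characters}
Fix embeddings of $\Qbar$ in $\CC$ and in $\Cp$. Let $k$ be the residue field of $\Cp$ and let $W=W(k)$. Let $F$ be a number field of degree $2g$ that contains a CM field; no other totally imaginary field has critical values. A CM type $\Sigma$ of $F$ is always one lifted from a CM subfield. It is the disjoint union of the sets $\Sigma_v$ of those embeddings that induce a given place $v \mid p$. Its signature is the family of integers $g_v=|\Sigma_v|$. The ordinary case is the one in which every $g_v$ is $0$ or $[F_v:\Qp]$.

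If $n=(n_\tau)$ is a family of integers indexed by the embeddings of a field, we write $a^n=\prod_\tau \tau(a)^{n_\tau}$ and $|n|=\sum_\tau n_\tau$. A Hecke character $\chi$ has infinity type $n$ if $\chi((a))=a^n$ when $a \equiv 1$ modulo the conductor. It is critical of type $\Sigma$ if $\Sigma=\{\tau : n_\tau<0\}$.

Fix an ideal $\frf$ prime to $p$, small enough that no root of unity $\zeta \neq 1$ of $F$ is $\equiv 1 \bmod \frf$. Fix an integral ideal $\frc \neq \OO_F$ prime to $p\frf$. Let $\GG=\Gal(F(\frf p^\infty)/F)$. Our Artin maps send uniformizers to geometric Frobenius elements. If the conductor of $\chi$ divides $\frf p^\infty$, we see $\chi$ as a character $\GG \to \OO_{E_0}^\times$, with $E_0 \subset \Cp$ finite over $\Qp$. Let $V_\chi=E_0(\chi)$, and let $L_{p\frf}(\chi,s)$ be the $L$-function without its Euler factors at $p\frf$.

\subsection*{Periods}
Let $A/\Qbar$ be an abelian variety with complex multiplication by $\OO_F$ of type $\Sigma$. Let $(\omega_\tau)$ be an eigenbasis of $H^1_{\mathrm{dR}}(A)$ and take $\gamma \neq 0$ in $H_1(A(\CC),\QQ)$. The product $\prod_\tau (\int_\gamma \omega_\tau)^{n_\tau}$ is denoted by $\Omega_\infty^n \in \CC^\times$ for the complex integrals, and by $\Omega_p^n \in \bdr^\times$ for the $p$-adic ones (see \cite{Col92} and \S\ref{secerl}).

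\subsection*{The Bloch--Kato exponential}
Let $\exp : \ddr(F_v,V_\chi) \to H^1(F_v,V_\chi)$ be the exponential map of \cite{BK90}. Order each $\Sigma_v$, and extend each $\sigma \in \Sigma_v$ to an isomorphism $\tilde\sigma : \overline{F}_v \to \Qbar_p$. It induces a map $\bdr(\overline{F}_v) \otimes_{\Qp} E_0 \to \bdr$, and we write $x_\sigma$ for the image of $x \in \ddr(F_v,V_\chi)$. If $x=(x_{v,i})$ consists of $g_v$ elements of $\ddr(F_v,V_\chi)$ for each $v$, let
\[ \det(x) = \prod_{v \mid p} \det \big( (x_{v,i})_\sigma \big)_{1 \leq i \leq g_v,\ \sigma \in \Sigma_v} \in \bdr. \]

\subsection*{Main results}
Fix the signature $(g_v)$ of some CM type. There is no hypothesis on $p$.

\begin{enonce*}{Theorem A}
For every commutative profinite $\Zp$-algebra $R$ and every continuous character $\theta : \GG \to R^\times$, there is an $R$-multilinear form
\[ \zz_\theta : \prod_{v \mid p} H^1(F_v,R(\theta))^{g_v} \to W \widehat{\otimes}_{\Zp} R, \]
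antisymmetric in each group of $g_v$ variables and compatible with change of $R$, such that the following holds. For every CM type $\Sigma$ of signature $(g_v)$, there are a sign and an element $u \in \GG$ such that
\[ \zz_\chi(\exp x) = \pm \chi(u) \cdot (-1)^{|n|} \cdot \frac{\det(x)}{\Omega_p^n} \cdot \big(1-\Nm\frc \cdot \chi(\frc)\big) \cdot \Omega_\infty^n L_{p\frf}(\chi,0) \]
for all critical $\chi$ of type $\Sigma$ and of conductor dividing $\frf p^\infty$, and all $x$. Here $n$ is the infinity type of $\chi$.
\end{enonce*}

In this formula, we invert $p$ in $\zz_\chi$ and apply the map $W \otimes E_0 \to \Cp$. The proof shows that $\det(x)/\Omega_p^n$ is algebraic over $W[1/p]$ and that $\Omega_\infty^n L_{p\frf}(\chi,0) \in \Qbar$.

Taking $R=\Zp\dcroc{\GG}$, we get a $W\dcroc{\GG}$-valued alternating form on semi-local Iwasawa cohomology. It is bounded, it is defined over all of weight space, and it sees all the critical weights. If $F$ has only one place above $p$, this single form interpolates the critical values for all the CM types of $F$. Taking $R=\OO_{E_0}/p^m$, we get Kummer congruences: if $\chi \equiv \chi' \bmod p^m$, and if $\exp x$ and $\exp x'$ come from integral classes that agree modulo $p^m$, then the two right hand sides are integral and congruent modulo $p^m$.

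We do not prove that $\zz$ comes from a global class, nor that the interpolation formula characterizes it. Neither is needed for the following application.

\begin{enonce*}{Theorem B}
Let $\chi$ be a Hecke character of $F$ whose infinity type satisfies $n_\tau+n_{\overline{\tau}}=-1$ and $n_\tau \neq 0$ for all $\tau$. Let $p$ be an odd prime at which $F$ and $\chi$ are unramified. The central value $L(\chi \cdot (\nu \circ \Nm),0)$ is nonzero for all but finitely many Dirichlet characters $\nu$ of $p$-power conductor.
\end{enonce*}

For $g=1$ this is contained in Rohrlich's work \cite{Roh88}, and for ordinary $p$ it follows from \cite{Kat78} and \cite{KS25}.

Our starting point is Berger's description in \cite{Ber25} of the source of the Katz map as a quotient $\afont/Y$ of a perfectoid-like ring. In \S\ref{secprel} we replace it by a local cohomology module $\HH$, in any dimension. In \S\ref{secsym} we attach a cocycle with values in $\HH$ to $g_v$ Galois cohomology classes, and in \S\ref{secerl} we compute this cocycle on Bloch--Kato exponentials. These two sections contain the main new idea. They rest on Fargues' study \cite{Far20} of symmetric powers of the Fargues--Fontaine curve, which have been used for other purposes in \cite{LH} and \cite{BHHMS}. The linking class of \S\ref{seclink} is a dual version of the Eisenstein--Kronecker class of \cite{KS25}, and its evaluation is a variant of the computations of \cite{KS25} and \cite{BCG20}. The use of $p$-units in \S\ref{secint} follows Spiess \cite{Spi14}.

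\section{Preliminaries}
\label{secprel}

Throughout, $E \subset \Cp$ is a finite extension of $W[1/p]$, which we enlarge when needed. All our constructions are compatible with enlarging $E$. Multiplicative groups are given the discrete topology when we take their cohomology. The symbol $\pm$ denotes a sign that does not depend on the character under consideration. In \S\S\ref{secprel}--\ref{secerl}, the letter $g$ denotes the dimension of a $p$-divisible group; it will later be $g_v$.

Let $G_0$ be a $p$-divisible group over $k$. Its universal cover $\widetilde{G}_0=\varprojlim_p G_0$ is perfect, so it has a unique flat lift $\widetilde{G}$ to $\OO_E$, on which the quasi-isogenies of $G_0$ act. A lift of $G_0$ is a $p$-divisible group $G/\OO_E$ together with a quasi-isogeny from its special fiber to $G_0$. We then have $\widetilde{G}=\varprojlim_p G$ (\S 3.1 of \cite{SW13}). Let $T \subset V$ be the Tate module of $G$ and its rational version, and let $\pr_j : \widetilde{G} \to G$ be the projection with kernel $p^jT$, for $j \in \ZZ$.

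If $G_0$ is connected of dimension $g \geq 1$, then $\widetilde{G}=\Spf \afont$ with $\afont=\OO_E\dcroc{X_1^{1/p^\infty},\hdots,X_g^{1/p^\infty}}$, and we let
\[ \HH(G_0) = \varprojlim\nolimits_m H^g_{(X)}(\afont/p^m). \]
This is the module of series $\sum c_a X^a$, where $a \in \ZZ[1/p]^g$, all the $a_i$ are negative, and $c_a \to 0$ in $\OO_E$. If $G_0$ is \'etale, let $\HH(G_0)$ be the $p$-adic completion of $C_c^\infty(V,\OO_E)$. In general, $\HH(G_0)$ is the completed tensor product of the modules attached to the connected and \'etale parts. By the K\"unneth formula, $\HH$ takes products to completed tensor products.

In the rest of this section, $G_0$ is connected, $G$ is a lift, and $\HH=\HH(G_0)$. If $Z_1,\hdots,Z_g \in \afont$ are the pullbacks by some $\pr_j$ of coordinates on $G$, then $(p,Z)$ and $(p,X)$ have the same radical. Reduction modulo $p^m$ therefore gives a map
\begin{equation}
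\label{polar}
H^g_{(Z)}(\afont)[1/p] \to \HH[1/p].
\end{equation}
We call the elements of the source polar parts along $p^jT$. For an \'etale group, polar parts are simply continuous functions with compact support.

\begin{rema}
If $G$ has dimension $1$ and height $2$, then up to completion and extension of scalars, $\afont$ is the ring of \S 4 of \cite{Ber25}, and $Z^{-1}\afont/\afont \simeq \afont/Z$ is the source $\widehat{U}(G^\vee)$ of the Katz map. Passing to $\HH$ amounts to allowing poles of all orders along $V$.
\end{rema}

Let $|X|=\max |X_i|$. Inside $\Spa \afont$, let $\DD$ be the locus $p \neq 0$, let $\calY$ be the locus $|X| \neq 0$, and for an integer $r \geq 1$ let $\calY_r \subset \calY$ be the locus $|p| \leq |X|^r$. Let $Y=\calY \cap \DD$ and $Y_r=\calY_r \cap \DD$. These spaces are sousperfectoid, so Tate's acyclicity theorem holds for them (\S 6.3 and \S 11.2 of \cite{SW20}). If $\calF$ is a complex of sheaves on $\DD$, let $\RG_c(\DD,\calF)=\varinjlim_r \RG_{\DD \setminus Y_r}(\DD,\calF)$. Restriction to $Y_r$ gives a boundary map $\partial : \RG(Y,\calF) \to \RG_c(\DD,\calF)[1]$.

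\begin{lemm}
\label{residue}
We have $H^i(\calY,\OO)=H^i(Y,\OO)=H^{i+1}_c(\DD,\OO)=0$ for $i \geq g$. There are maps
\[ \red : H^{g-1}(\calY,\OO) \to \HH \quad\text{and}\quad \res : H^g_c(\DD,\OO) \to \HH[1/p], \]
commuting with the automorphisms of $\widetilde{G}$, such that $\res \circ\, \partial=\red$ on $H^{g-1}(\calY,\OO)$. The composite of $\res$ with $H^g_{(Z)}(\afont)[1/p] \to H^g_c(\DD,\OO)$ is the map \eqref{polar}.
\end{lemm}

\begin{proof}
Cover $\calY$, $\calY_r$, $Y$ and $Y_r$ by the $g$ open sets $|X_i|=|X|$. These sets and their intersections are affinoid or quasi-Stein, and so is $\DD$. This gives the vanishing. It also gives $H^g_c(\DD,\OO)=\varinjlim_r \overline{H}(Y_r)$, where $\overline{H}$ means $H^{g-1}(\cdot,\OO)$, taken modulo the functions that extend across $X=0$ if $g=1$.

Write $|a|=\sum a_i$. On the intersection of the $g$ open sets, the functions are series $\sum c_a X^a$ indexed by $a \in \ZZ[1/p]^g$. For $\calY_r$, the conditions are $c_a \in \OO_E$ and $\val_p(c_a)+|a|/r \to +\infty$. For $Y_r$, they are $c_a \in E$ and $\val_p(c_a)+\rho|a| \to +\infty$ for all $0<\rho \leq 1/r$. Leaving out the $i$-th open set gives the series in which $a_i \geq 0$. Hence $\overline{H}(\calY_r)$ and $\overline{H}(Y_r)$ consist of the series in which all the $a_i$ are negative.

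The coefficients of such a series tend to $0$, so that $\overline{H}(\calY_r)[1/p] \to \overline{H}(Y_r)$ is bijective. Likewise, the natural map $H^g_{(X)}(\afont/p^m) \to \overline{H}(\calY_r)/p^m$ is bijective. We get canonical maps $\overline{H}(\calY_r) \to \HH$, and these define both $\red$ and $\res$. Finally, the locus $Z=0$ does not meet $\calY_r$ if $r$ is large, so the two maps of the last claim both factor through $\overline{H}(\calY_r)[1/p]$.
\end{proof}

Let $\ell_1,\hdots,\ell_g \in \OO(\DD)$ be the coordinates of $\log_G \circ \pr_0$ in some basis of $\Lie G \otimes E$. Their common zero locus is the locally profinite set $V/\Gal(\overline{E}/E)$, which we also denote by $V$. Given integers $\alpha_i \geq 1$, consider the Koszul complex
\[ K = \bigotimes\nolimits_i \, [\OO \to \ell_i^{-\alpha_i} \OO], \]
placed in degrees $0,\hdots,g$. It has a projection $K \to \OO$.

\begin{lemm}
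\label{koszul}
The complex $K$ has only one nonzero cohomology sheaf $\calM$, which is in degree $g$ and is supported on $V$. The same holds on $\DD \times P$ if $P$ is a profinite set. The compactly supported sections of $\calM$ are polar parts, and $\Gamma_c(V,\calM)=H^g_c(\DD,K) \to H^g_c(\DD,\OO) \to \HH[1/p]$ is the map \eqref{polar}, up to sign.
\end{lemm}

\begin{proof}
The sets $\pr_j^{-1}(B)$, with $B$ an affinoid of the generic fiber of $G$, form a basis of the topology of $\DD$. Since $\log_G$ is \'etale, the corresponding Koszul complex over $\OO(B)$ is strictly exact outside degree $g$, and its cokernel is supported on the torsion points. The map $[p]^*$ makes $\OO(G)$ a free module over itself, with $1$ as part of a basis. Hence $\OO(\pr_j^{-1}(B) \times P)$ is a completed direct sum of copies of $\OO(B)$. This proves the first two claims. It also shows that the sections of $\calM$ on $p^jT$ lie in $\afont \otimes_{\OO(G)} H^g_{(Z)}(\OO(G))[1/p] = H^g_{(Z)}(\afont)[1/p]$, by the usual map from Koszul cohomology to local cohomology. The last claim now follows from Lemma \ref{residue}.
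\end{proof}

\section{Symmetric powers}
\label{secsym}

Let $L$ be an extension of $\Qp$ of degree $d$. We work with v-sheaves on perfectoid spaces over $k$. If $S=\Spa(B,B^+)$ has pseudo-uniformizer $\varpi$, let $\calY_S$ be the locus $[\varpi] \neq 0$ in $\Spa(W(B^+) \otimes_W \OO_E)$, and let $Y_S$ be its generic fiber. The functors $\calA : S \mapsto \OO(\calY_S)$ and $\calB : S \mapsto \OO(Y_S)$ are v-sheaves, and their cohomology on a perfectoid space $S$ is $\RG(\calY_S,\OO)$ and $\RG(Y_S,\OO)$ (\S II.1 and the proof of Proposition II.2.1 of \cite{FS}).

For $g \geq 1$, let $\calS_g$ be the sheaf of fiberwise nonzero sections of $\OO(g)$ on the Fargues--Fontaine curve of $L$, and let $\Div^g=\calS_g/\underline{L}^\times$. Multiplication of sections gives maps
\[ m : \calS_1^g \to \calS_g \quad\text{and}\quad \pi : (\Div^1)^g \to \Div^g. \]
We use the following facts, for which see \cite{Far20} and \S\S II.2--II.3 of \cite{FS}.
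\begin{enumerate}
\item The map $\pi$ is proper and quasi-pro-\'etale, and $\Div^g$ is the quotient sheaf $(\Div^1)^g/\mathfrak{S}_g$.
\item We have $\Div^1=(\Spd L/\varphi^{\ZZ}) \times \Spd k$. It carries the $G_L$-torsor given by $\overline{L}$, so that a representation of $G_L$ defines a local system, and Galois cohomology maps to the cohomology of that local system. The associated $G_L^{\mathrm{ab}}$-torsor is isomorphic to the pushout of the Lubin--Tate torsor $\calS_1$ by the Artin map. We fix such an isomorphism.
\item Let $G_0/k$ be a $p$-divisible group of height $d$ and dimension $g \geq 1$ with an action of $\OO_L$. It is connected, and there is an $L^\times$-equivariant isomorphism $\widetilde{G}_0 \setminus \{0\} \simeq \calS_g$ given by Dieudonn\'e theory. We fix one. We then have $\calY_{\calS_g}=\calY$ and $Y_{\calS_g}=Y$.
\end{enumerate}

Let $R$ be a $\Zp$-algebra that is finitely generated as a module, and let $\theta : G_L \to R^\times$ be a continuous character, seen also as a character of $L^\times$. Let $R(\theta)$ be the sheaf on $\Div^g$ of continuous $R$-valued functions $f$ on $\calS_g$ such that $f(ax)=\theta(a)^{-1}f(x)$. For $g=1$, this is the local system attached to $\theta$ in (2). We have $\pi^*R(\theta)=R(\theta)^{\boxtimes g}$. We write $\HH(\theta)$ for $\HH(G_0) \otimes_{\Zp} R$ with the action $(af)(x)=\theta(a)f(ax)$, and we twist sheaves in the same way.

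\begin{lemm}
\label{trace}
Let $\calF$ be a bounded complex of sheaves on $\Div^g$, each of which has no higher cohomology on strictly totally disconnected spaces. There is a map $\pi_* : H^i((\Div^1)^g,\pi^*\calF) \to H^i(\Div^g,\calF)$, functorial in $\calF$ and compatible with base change, such that $\pi_*\pi^*=g!$, $\pi^*\pi_*=\sum_{w \in \mathfrak{S}_g} w^*$, and $\pi_*w^*=\pi_*$ for $w \in \mathfrak{S}_g$.
\end{lemm}

\begin{proof}
By (1) and Lemma 7.19 of \cite{Sch17}, the pullback under $\pi$ of a strictly totally disconnected space is affinoid pro-\'etale over it, and hence strictly totally disconnected. Therefore $\mathrm{R}\pi_*\pi^*\calF=\pi_*\pi^*\calF$. By (1) again, $(\pi_*\pi^*\calF)^{\mathfrak{S}_g}=\calF$ term by term. The required map is induced by $\sum_w w^* : \pi_*\pi^*\calF \to \calF$.
\end{proof}

The torsor $\calS_g$ splits over any strictly totally disconnected space. Hence Lemma \ref{trace} applies to $R(\theta)$, and to the $\calB$-modules that become free of finite rank on $\calS_g$. By Lemma \ref{residue}, we have $L^\times$-equivariant maps
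\[ \RG(\calS_g,R) \to \RG(\calY,\OO) \otimes^{\mathrm{L}}_{\Zp} R \xrightarrow{\red} (\HH \otimes_{\Zp} R)[1-g]. \]
They induce a map $H^g(\Div^g,R(\theta)) \to H^1(L^\times,\HH(\theta))$, which we still denote by $\red$.

\begin{defi}
\label{defc}
If $c_1,\hdots,c_g \in H^1(L,R(\theta))$, let
\[ \cc(c_1,\hdots,c_g) = \red \big( \pi_*(c_1 \boxtimes \cdots \boxtimes c_g) \big) \in H^1(L^\times,\HH(\theta)). \]
If $G_0$ is \'etale, so that $g=0$, fix a basis $t_0$ of $V$ over $L$ and let $f(at_0)=\theta(a)^{-1}$. We then let $\cc \in H^1(L^\times,\HH(\theta))$ be the class of the cocycle $a \mapsto (a-1)(f \cdot 1_{V \setminus T})$.
\end{defi}

The map $\cc$ is $R$-multilinear and compatible with change of $R$. It is antisymmetric because $\pi_*w^*=\pi_*$ and the $c_i$ have odd degree.

\section{The explicit reciprocity law}
\label{secerl}

Let $E_0 \subset E$ be a finite extension of $\Qp$ that contains all the conjugates of $L$. Each embedding $\tau : L \to E_0$ gives a map from $Y_S$ to the curve of $L$. The pullback of $\OO(1)$ is trivial, functorially in $S$, and we fix a trivialization. The universal section of $\OO(g)$ then becomes a function $s_\tau \in \calB(\calS_g)$, and
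\[ s_\tau(ax)=\tau(a)s_\tau(x), \qquad m^*s_\tau = s_{1,\tau} \cdots s_{g,\tau}, \]
where $s_{i,\tau}$ is $s_\tau$ on the $i$-th factor of $\calS_1^g$. A nonzero section of $\OO(1)$ has only one zero, so for $g=1$ no two of the $s_\tau$ have a common zero.

Let $G_0$ be of height $d$ and dimension $g \geq 0$, with an action of $\OO_L$. Let $\Sigma$ be a set of $g$ embeddings of $L$. Let $G$ be a lift of $G_0$ of type $\Sigma$: it has a compatible action of $\OO_L$, and $L$ acts on $\Lie G \otimes E$ by the characters in $\Sigma$. Let $G^\natural$ be its universal vector extension. There is a map $\iota : \widetilde{G} \to G^\natural$ given by $(x_j) \mapsto \lim p^j\hat{x}_j$, where $\hat{x}_j$ is any lift of $x_j$. By \S 3.2 and \S 3.5 of \cite{SW13}, the eigencoordinates of the quasi-logarithm $\log \circ\, \iota$ are the $s_\tau$, up to constants in $E^\times$. If $g=0$, we take this as the definition of the $s_\tau$.

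In particular, the $s_\sigma$ with $\sigma \in \Sigma$ are coordinates of $\log_G \circ \pr_0$. A nonzero $t \in V$ is a $\Cp^\flat$-point of $\widetilde{G}_0$, and the nonzero elements $s_\tau(t)$ of $\calB(\Cp^\flat) \subset \bdr^+$ are its $p$-adic periods.

Let $\theta : G_L \to \OO_{E_0}^\times$ be a character such that $\theta(a)=a^{-n}$ for $a$ near $1$, with $\Sigma=\{\tau : n_\tau<0\}$. We invert $p$, and we use the inclusion $E_0 \subset E$ to see $\cc$ as taking values in $H^1(L^\times,\HH[1/p])$, with the action twisted by $\theta$. We do the same for $\calB(\theta)$.

Fix $t \neq 0$ in $V$. The function $h(at)=\theta(a)^{-1}a^{-n}$ is locally constant on $V \setminus \{0\}$, and it is Galois invariant if $E$ is large enough. Write $s^n=\prod_\tau s_\tau^{n_\tau}$. In the notation of Lemma \ref{koszul}, with $\alpha_\sigma=-n_\sigma$, we get a section
\[ \phi = h \cdot s^n \in \Gamma(V \setminus \{0\},\calM), \]
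which is invariant under the twisted action of $L^\times$ (if $g=0$, it is a function on $V \setminus \{0\}$). For $j \in \ZZ$, let $\Phi_j \in \HH[1/p]$ be the polar part obtained by restricting $\phi$ to $\{at : \val_L(a)=j\}$. The group $L^\times$ permutes the $\Phi_j$ through $L^\times/\OO_L^\times=\ZZ$. Let $[\phi]$ be the class of the cocycle
\[ a \mapsto (a-1) \sum\nolimits_{j<0} \Phi_j, \]
whose values are finite sums. We define $x_\sigma$ as in the introduction.

\begin{theo}
\label{erl}
There exists $u \in G_L^{\mathrm{ab}}$, independent of $\theta$, such that if $x_1,\hdots,x_g \in \ddr(L,E_0(\theta))$, then $\det((x_i)_\sigma)/s(t)^n \in E$ and
\[ \cc(\exp x_1,\hdots,\exp x_g) = \pm\theta(u) \cdot \frac{\det((x_i)_\sigma)}{s(t)^n} \cdot [\phi]. \]
\end{theo}

The right hand side is unchanged if we rescale the $s_\tau$. If we change $t$ or the $\tilde\sigma$, it is multiplied by the value of $\theta$ at a fixed element of $G_L^{\mathrm{ab}}$. We may therefore choose them as we like. If $g=0$, take $t=t_0$. The theorem then holds by Definition \ref{defc}.

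Assume from now on that $g \geq 1$. Each $\sigma \in \Sigma$ defines a point of $\Div^1(\Cp^\flat)$. Let $t_\sigma \in \calS_1(\Cp^\flat)$ be a point above it. This is a nonzero element of the rational Tate module of the Lubin--Tate group $G_\sigma$ of type $\{\sigma\}$. We choose $\tilde\sigma$ so that it gives the same point of the $G_L^{\mathrm{ab}}$-torsor as $t_\sigma$. The product $m((t_\sigma)_\sigma)$ is a zero of every $s_\sigma$ with $\sigma \in \Sigma$. Hence it belongs to $V$, and we take it as our $t$. Note that $s(t)^n=\prod_\sigma s(t_\sigma)^n$.

Write $\ddr(L,E_0(\theta))=\oplus_\tau D_\tau$. Each $D_\tau$ is a line, whose filtration jumps in degree $n_\tau$. If $\tau \notin \Sigma$, then $D_\tau$ is killed by $\exp$ and by the maps $x \mapsto x_\sigma$. Both sides of the formula are alternating, so it is enough to treat the case where $\Sigma=\{\sigma_1,\hdots,\sigma_g\}$ and $x_i \in D_{\sigma_i}$.

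We start with dimension one. For $\sigma \in \Sigma$, let $K_\sigma$ be the complex $[\calB \to s_\sigma^{n_\sigma}\calB]$ on $\Div^1$. Let $\phi_\sigma \in H^1(\calS_1,K_\sigma)$ be the polar part along $s_\sigma=0$ of $h_\sigma \cdot s^n$, where $h_\sigma(at_\sigma)=\theta(a)^{-1}a^{-n}$. This makes sense because the other $s_\tau$ are invertible along that divisor.

\begin{lemm}
\label{dimone}
If $x \in D_\sigma$, then $\lambda_\sigma=x_\sigma/s(t_\sigma)^n$ belongs to $E$. The image of $\exp x$ in $H^1(\Div^1,\calB(\theta))$ comes from a class $\kappa_\sigma \in H^1(\Div^1,K_\sigma(\theta))$ whose restriction to $\calS_1$ is $\pm\lambda_\sigma\phi_\sigma$.
\end{lemm}

\begin{proof}
If an element of $\Gal(\overline{E}/E)$ sends $t_\sigma$ to $at_\sigma$, it multiplies $x_\sigma$ by $\theta(a)^{-1}$ and $s(t_\sigma)^n$ by $a^n$. These factors are equal if $E$ is large. Hence $\lambda_\sigma$ is invariant, and so it belongs to $E$.

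Choose $b \in \mathbf{B}_{\mathrm{cris}}^{\varphi=1} \otimes E_0(\theta)$ that is congruent to $x$ modulo $\bdr^+ \otimes E_0(\theta)$. By definition, $\exp x$ is the class of the coboundary of $b$. The elements of $\mathbf{B}_{\mathrm{cris}}^{\varphi=1}$ are Frobenius-invariant meromorphic functions, with poles only along the Frobenius orbit of the untilt. Hence $b$ defines a section of $\calB[1/\prod_\tau s_\tau](\theta)$ on the $G_L$-torsor over $\Div^1$. Its polar part is given by $x$. It is therefore $G_L$-invariant, supported on $s_\sigma=0$, and of order at most $-n_\sigma$. We get a section of $(s_\sigma^{n_\sigma}\calB/\calB)(\theta)$ on $\Div^1$ whose image by the connecting map is $\exp x$. Up to sign, this section is $\kappa_\sigma$.

The divisor $s_\sigma=0$ of $Y_{\calS_1}$ is a disjoint union of spectra of fields, namely completions of the Lubin--Tate tower over $E$. A polar part along it is therefore determined by its expansions in $\bdr/\bdr^+$ at the points $at_\sigma$. If it is invariant under $L^\times$, it is determined by its expansion at $t_\sigma$. That expansion is $x_\sigma$, both for our section and for $\lambda_\sigma\phi_\sigma$.
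\end{proof}

Let $K=\bigotimes_{\sigma \in \Sigma} [\calB \to s_\sigma^{n_\sigma}\calB]$ on $\Div^g$. For $w \in \mathfrak{S}_g$, the complex $\pi^*K$ contains
\[ K_w = \bigotimes\nolimits_{j} \, [\calB \to s_{w(j),\sigma_j}^{n_{\sigma_j}} \calB]. \]
The product $\kappa_{\sigma_1} \boxtimes \cdots \boxtimes \kappa_{\sigma_g}$ is a class in $K_{\mathrm{id}}(\theta)$, and hence in $\pi^*K(\theta)$. Let $\kappa \in H^g(\Div^g,K(\theta))$ be its image by $\pi_*$, and let $\lambda=\prod_\sigma \lambda_\sigma$.

\begin{prop}
\label{product}
The restriction of $\kappa$ to $\calS_g$ is $\pm\lambda\phi \in H^g(\calS_g,K)=\Gamma(V \setminus \{0\},\calM)$.
\end{prop}

\begin{proof}
Let $Y'=Y_{\calS_1^g}$. We first show that $\oplus_w K_w \to m^*K$ is a quasi-isomorphism on $Y'$. If $y \in Y'$, the $g$ sets $I_j=\{i : s_{i,\sigma_j}(y)=0\}$ are pairwise disjoint. If one of them is empty, all our complexes are acyclic near $y$. Otherwise, $I_j=\{w(j)\}$ for a unique $w$. Near $y$ we then have $K_w=m^*K$, and the other $K_{w'}$ are acyclic.

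The complex $K_w$ is the restriction to $Y'$ of the complex of Lemma \ref{koszul} for a product of the groups $G_\sigma$. Hence $m^*K$ has only one cohomology sheaf, in degree $g$, and this remains true on $Y' \times P$ for $P$ profinite.

The pullback of $\pi$ to $\calS_g$ is the map $\calS_1^g/\underline{\Delta} \to \calS_g$, where $\Delta$ is the kernel of the product $(L^\times)^g \to L^\times$. Consider
\[ H^g(\calS_g,K) \to H^g(\calS_1^g/\underline{\Delta},K) \to H^g(\calS_1^g,K). \]
The first map is injective by Lemma \ref{trace}, since $g!$ is invertible in $\calB$. The second is injective by the Cartan--Leray spectral sequence, since $K$ has no cohomology in degrees $<g$ on any $\calS_1^g \times \underline{\Delta}^j$. It is therefore enough to prove the proposition after applying $m^*$, where it reads
\[ \sum\nolimits_{w} w^*(\phi_{\sigma_1} \boxtimes \cdots \boxtimes \phi_{\sigma_g}) = \pm m^*\phi. \]
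This is an equality between sections of a sheaf on $Y'$. The sheaf is supported on $g!$ disjoint closed sets, which are permuted by $\mathfrak{S}_g$. Both sides are invariant, so we only have to look at the set of points $(a_1t_{\sigma_1},\hdots,a_gt_{\sigma_g})$. Only the term $w=\mathrm{id}$ contributes there. On this set we have $m^*h=h_{\sigma_1} \boxtimes \cdots \boxtimes h_{\sigma_g}$, by the choice of $t$. Since also $m^*s^n=s^n \boxtimes \cdots \boxtimes s^n$, the equality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{erl}]
By the functoriality of $\pi_*$, the classes $\kappa$ and $\pi_*(\exp x_1 \boxtimes \cdots \boxtimes \exp x_g)$ have the same image in $H^g(\Div^g,\calB(\theta))$. By Lemma \ref{residue}, we can therefore compute $\cc(\exp x_1,\hdots,\exp x_g)$ as follows: pull $\kappa$ back to an $L^\times$-equivariant class on $Y$, and apply first $\partial$, then $K \to \OO$, and then $\res$.

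The complex $\RG(Y,K)$ is concentrated in degree $g$, so by Proposition \ref{product} the equivariant class is $\pm\lambda\phi$. On $K$, the map $\partial$ is the connecting map of
\[ 0 \to \Gamma_c(V,\calM) \to \Gamma(V,\calM) \to \varinjlim\nolimits_r \Gamma(V \cap Y_r,\calM) \to 0. \]
The image of $\phi$ in the last term lifts to the section of $\calM$ that equals $\phi$ on $\{at : \val_L(a)<0\}$ and is zero elsewhere. By Lemma \ref{koszul}, the result is $\pm\lambda[\phi]$. Finally, $\lambda=\det((x_i)_\sigma)/s(t)^n$.
\end{proof}

\section{The linking class}
\label{seclink}

We return to the notation of the introduction. Let $r$ be the number of places of $F$ above $p$. Let $U$ be the group of units of $\OO_F[1/p]$ that are $\equiv 1 \bmod \frf$, and let $U_0=U \cap \OO_F^\times$. These are free abelian groups of ranks $g-1+r$ and $g-1$. We orient them, so that their top cohomology with trivial coefficients is identified with the coefficients.

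Let $A_0/k$ be the reduction of an abelian variety with complex multiplication by $\OO_F$ whose type has signature $(g_v)$. The group $A_0[v^\infty]$ has height $[F_v:\Qp]$ and dimension $g_v$. Let $\HH_v=\HH(A_0[v^\infty])$, so that $\HH=\HH(A_0[p^\infty])$ is the completed tensor product of the $\HH_v$.

The scheme $\widetilde{A}=\varprojlim_p A_0$ is perfect, and $U$ acts on it. If $R$ is a $\Zp$-algebra of finite cardinality, let $R_E=\OO_E \otimes_{\Zp} R$, and let $\OO_R$ be the sheaf $W(\OO_{\widetilde{A}}) \otimes_W R_E$. Let $\mathcal{Z}$ be the family of supports formed by the preimages of the $A_0[p^j]$. It is stable under $U$.

\begin{lemm}
\label{cover}
We have $\RG(\widetilde{A},\OO_R)=R_E$ and $\RG_{\mathcal{Z}}(\widetilde{A},\OO_R)=(\HH \otimes_{\Zp} R)[-g]$.
\end{lemm}

\begin{proof}
By d\'evissage, the first claim reduces to $\RG(\widetilde{A},\OO)=k$. This holds since $[p]^*$ acts on $H^i(A_0,\OO)$ by $p^i$. The local cohomology of $A_0$ at a closed point is concentrated in degree $g$, and this passes to the limit and to $\OO_R$. The remaining group only depends on the formal completion along $\mathcal{Z}$, which is the universal cover of $A_0[p^\infty]$.
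\end{proof}

The torsion points of $A_0$ of order prime to $p$ lift uniquely to torsion points of $\widetilde{A}$. Let $D$ be a $U$-invariant and finitely supported $\ZZ$-valued function on these points, with $D(0)=0$ and $\sum_x D(x)=0$. Let $\ev_D=\sum_x D(x) \cdot x^*$. Lemma \ref{cover} gives a triangle
\[ R_E \to \varinjlim\nolimits_{Z \in \mathcal{Z}} \RG(\widetilde{A} \setminus Z,\OO_R) \to (\HH \otimes R)[1-g] \]
in the derived category of $R_E[U]$-modules. The map $\ev_D$ goes from the middle term to $R_E$, and it is zero on the first term. It therefore factors through a map
\[ \xi_D : (\HH \otimes R)[1-g] \to R_E. \]
The factorization is unique because $\mathrm{Ext}^{-1}(R_E,R_E)=0$. In particular, it is compatible with change of $R$. We call $\xi_D$ the linking class. It induces maps
\[ \langle \xi_D,\cdot \rangle_U : H^r(U,\HH \otimes R) \to R_E \quad\text{and}\quad \langle \xi_D,\cdot \rangle_{U_0} : (\HH \otimes R)^{U_0} \to R_E. \]
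Taking the limit over $R=\ZZ/p^m$ and inverting $p$, we get $E$-linear forms on $H^r(U,\HH[1/p])$ and on $\HH[1/p]^{U_0}$. We now compute the second one on polar parts.

Let $A/\Qbar$, $\Sigma$, $\gamma$ and the $\omega_\tau$ be as in the introduction, and let $n$ satisfy $\Sigma=\{\tau : n_\tau<0\}$. Let $A^\natural \to A$ be the universal vector extension, and let $\calU$ be the direct image of its structure sheaf. It is an increasing union of vector bundles, and $\RG(A,\calU)=\Qbar$ by Th\'eor\`eme 2.4.1 of \cite{Lau96}.

Every torsion point $x$ of $A$ lifts uniquely to a torsion point of $A^\natural$, at which we can evaluate sections of $\calU$. The $\omega_\tau$ are invariant forms on $A^\natural$. Let $z_\tau$ be their formal primitives along the fiber of $x$, normalized to vanish at the torsion point. The $z_\sigma$ with $\sigma \in \Sigma$ are coordinates on $A$ at $x$, so that $z^n$ defines a class $[z^n]_x \in H^g_x(A,\calU)$.

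Let $f$ be a $\Qbar$-valued function on the torsion points, with finite support $X$, such that $f(\epsilon x)=\epsilon^{-n}f(x)$ for $\epsilon \in U_0$. The class $\Phi_f=\sum_x f(x)[z^n]_x$ is $U_0$-invariant. It defines an equivariant class, since there is no local cohomology in degrees $<g$. As $H^g(U_0,\Qbar)=0$, it is the boundary of some $\eta \in H^{g-1}_{U_0}(A \setminus X,\calU)$, which is unique up to $H^{g-1}(U_0,\Qbar)$. If $D$ is a $U_0$-invariant and finitely supported function on the torsion points outside $X$, with sum $0$, then
\[ \lk(f,D) = \ev_D(\eta) \in H^{g-1}(U_0,\Qbar)=\Qbar \]
does not depend on $\eta$.

\begin{prop}
\label{complex}
The series
\[ \sum_{\lambda \in F^\times/U_0} \Big( \sum_{x \in X} f(x)D(x+\lambda\gamma) \Big) \lambda^n |\Nm\lambda|^{-s} \]
extends to an entire function of $s$, and $\lk(f,D)$ is $\pm\Omega_\infty^n$ times its value at $s=0$.
\end{prop}

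\begin{proof}
Write $H_1(A(\CC),\ZZ)=\mathfrak{a}\gamma$, and let $\alpha_\sigma=-n_\sigma$ and $\beta_\sigma=n_{\overline{\sigma}}$ for $\sigma \in \Sigma$. We have $A^\natural(\CC)=(F \otimes \CC)/\mathfrak{a}$. Let $y_\sigma$ and $w_\sigma$ be the coordinates given by $\sigma$ and $\overline{\sigma}$. The $y_\sigma$ come from $A(\CC)$, the torsion points lie on $w=\overline{y}$, and $[z^n]_0=\Omega_\infty^n[w^\beta y^{-\alpha}]$.

Let $\calH=\RR_{>0}^\Sigma$, with coordinates $\rho_\sigma$. We let $\epsilon \in U_0$ act by $\rho_\sigma \mapsto |\sigma(\epsilon)|^{-2}\rho_\sigma$. The equivariant cohomology of $\calU$ on an invariant open subset of $A(\CC)$ is computed by the invariant forms in the $d\overline{y}_\sigma$ and $d\rho_\sigma$, whose coefficients are smooth in $(y,\rho)$ and polynomial in $w$. The differential is $\delta=\overline{\partial}_y+d_\rho$. Let
\[ \mu = \bigwedge_{\sigma \in \Sigma} \frac{w_\sigma^{\beta_\sigma}(\rho_\sigma\overline{y}_\sigma)^{\alpha_\sigma-1}}{(\alpha_\sigma-1)!} e^{-\rho_\sigma|y_\sigma|^2} \delta(\rho_\sigma\overline{y}_\sigma), \qquad
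\Theta = \sum_{\lambda \in F} f(\lambda\gamma)\, \mu(y-\lambda,w-\overline{\lambda},\rho). \]
The form $\mu$ is closed and $\epsilon^*\mu=\epsilon^n\mu$, so that $\Theta$ is closed and invariant.

Let $\Theta_t$ be the pullback of $\Theta$ by $\rho \mapsto t\rho$. Outside $X$, it decays exponentially as $t \to \infty$. By Poisson summation, it is exponentially close to its constant Fourier coefficient $\Theta^0$ as $t \to 0$. The integral over $\CC$ of $\overline{y}^j e^{-\rho|y|^2}$ vanishes for $j>0$. Hence $\Theta^0=0$ unless all the $\alpha_\sigma$ are $1$, in which case $\Theta^0$ is a constant multiple of $\bigwedge_\sigma (w_\sigma-\overline{y}_\sigma)^{\beta_\sigma}d\overline{y}_\sigma$. Replacing one factor of this product by a multiple of $(w_\sigma-\overline{y}_\sigma)^{\beta_\sigma+1}$, we get an invariant form $\eta^0$ with $\delta\eta^0=\Theta^0$ that vanishes at the torsion points.

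Let $i$ be the contraction with $\sum_\sigma \rho_\sigma \partial/\partial\rho_\sigma$. Since $i\Theta^0=0$, the form
\[ \eta' = \eta^0 + \int_0^\infty i\Theta_t \, \frac{dt}{t} \]
is defined outside $X$. It is invariant, and it is closed by Cartan's formula. Near $x \in X$, it is the sum of a smooth closed form and of $f(x)$ times a translate of $\int_0^\infty i\mu_t \, dt/t$. If $\alpha=(1,\hdots,1)$ and $\beta=0$, this last form is, for fixed $\rho$, the Bochner--Martinelli kernel. It represents the \v{C}ech cocycle $\pm 1/\prod y_\sigma$ (\S 5.1 of \cite{GH78}). Applying the operator $\prod_\sigma w_\sigma^{\beta_\sigma}(-\partial/\partial y_\sigma)^{\alpha_\sigma-1}/(\alpha_\sigma-1)!$, we see that in general it represents $\pm w^\beta y^{-\alpha}$.

The classes $\eta$ and $\pm\Omega_\infty^n\eta'$ therefore have the same boundary. Their difference extends to $A(\CC)$, so by GAGA it comes from $H^{g-1}(U_0,\CC)$ and is killed by $\ev_D$. Integrating $\ev_D(\eta')$ over the compact torus $\calH/(\RR_{>0} \times U_0)$, we find that
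\[ \lk(f,D) = \pm\Omega_\infty^n \int_{\calH/U_0} \ev_D(\Theta). \]
The form $\ev_D(\Theta)$ decays exponentially at both ends of $\calH/U_0$. Its integral against $(\prod \rho_\sigma)^s$ is thus an entire function of $s$. If the real part of $s$ is large, this integral unfolds to the series of the proposition multiplied by $\prod_\sigma \Gamma(\alpha_\sigma+s)/\Gamma(\alpha_\sigma)$. This implies the claims.
\end{proof}

Choose a model of $A$ with good reduction over $\OO_E$, and assume that we are given an $\OO_F$-linear isogeny of $p$-power degree from its special fiber to $A_0$. This identifies the prime-to-$p$ torsion of $A$ with that of $A_0$. A perfect scheme has only one flat lift, so it also identifies $\varprojlim_p A$ modulo $p^m$ with $(\widetilde{A},\OO_{\ZZ/p^m})$. The formula of \S\ref{secerl} defines a map $\iota$ from this scheme to $A^\natural$. If $X \subset A[p^\infty]$, we get a polar part $\iota^*\Phi_f \in \HH[1/p]^{U_0}$.

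\begin{lemm}
\label{compare}
If $X \subset A[p^\infty]$ and $D$ is as in the definition of $\xi_D$, then $\langle \xi_D,\iota^*\Phi_f \rangle_{U_0}=\pm\lk(f,D)$.
\end{lemm}

\begin{proof}
We work over $\OO_E$. The closure $\overline{X}$ of $X$ does not meet the support of $D$. Quasi-coherent cohomology and the cohomology of $U_0$ commute with inverting $p$. After multiplying $f$ by a power of $p$, we may therefore assume that $\Phi_f$ is the boundary of a class $\eta \in H^{g-1}_{U_0}(A \setminus \overline{X},\calU)$. Modulo $p^m$, the class $\iota^*\Phi_f$ is then the boundary of $\iota^*\eta$, so that $\langle \xi_D,\iota^*\Phi_f \rangle_{U_0} \equiv \pm\ev_D(\iota^*\eta)$. Since $\iota$ is a homomorphism, it preserves torsion points, and $\ev_D(\iota^*\eta) \equiv \ev_D(\eta)$. This holds for all $m$.
\end{proof}

\section{Interpolation of $L$-values}
\label{secint}

We now prove Theorem A. Let $\mathbb{A}$ be the ring of finite adeles of $F$ away from $p$, let $\widehat{\OO}$ be its ring of integers, and let $J=\{y \in \widehat{\OO}^\times : y \equiv 1 \bmod \frf\}$. We have $U=F^\times \cap J$. Fix an $\widehat{\OO}$-basis $e$ of the prime-to-$p$ Tate module of $A_0$. It identifies the prime-to-$p$ torsion of $A_0$ with $\mathbb{A}/\widehat{\OO}$. Consider the function
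\[ \Psi = 1_{1+\frf\widehat{\OO}} \cdot (1-\Nm\frc \cdot 1_{\frc\widehat{\OO}}) \]
on $\mathbb{A}$. It is invariant under multiplication by $J$ and under translation by $\frf\frc\widehat{\OO}$. It vanishes at $0$, and its integral is $0$. Choose representatives $b \in \frf\frc\widehat{\OO}$ of the finite group $\mathbb{A}^\times/F^\times J$. Each $D_b(x)=\Psi(-bx)$ is then a function on $\mathbb{A}/\widehat{\OO}$ that defines a linking class.

Let $R$ be of finite cardinality and let $\theta : \GG \to R^\times$ be a character, with components $\theta_v$. Definition \ref{defc} gives maps $\cc_v : H^1(F_v,R(\theta))^{g_v} \to H^1(F_v^\times,\HH_v(\theta_v))$. The character $\prod_{v \mid p}\theta_v$ is trivial on $U$. We can therefore restrict these classes to $U$ and take their cup product, which lies in $H^r(U,\HH \otimes R)$.

\begin{defi}
\label{defz}
Take $\OO_E=W$. If $c=(c_v)$ with $c_v \in H^1(F_v,R(\theta))^{g_v}$, let
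\[ \zz_\theta(c) = \sum_b \theta(b) \cdot \Big\langle \xi_{D_b}, \bigcup_{v \mid p} \cc_v(c_v) \Big\rangle_U \in W \otimes_{\Zp} R. \]
If $R$ is profinite, we take the limit over its finite quotients.
\end{defi}

The form $\zz_\theta$ is multilinear, antisymmetric in each group of variables, and compatible with change of $R$. It only involves $A_0$, and not a lift of it. The next lemma is the reason why it sees several CM types.

\begin{lemm}
\label{tate}
If $\Sigma$ has signature $(g_v)$, there is an abelian variety $A$ of type $\Sigma$ whose reduction has an $\OO_F$-linear isogeny of $p$-power degree to $A_0$.
\end{lemm}

\begin{proof}
Take any $A$ of type $\Sigma$, and descend its reduction and $A_0$ to a common finite field. The two Frobenius endomorphisms lie in $F$. They are units away from $p$ and have the same complex absolute values. Their valuations above $p$ are determined by the slopes $g_v/[F_v:\Qp]$. Their ratio is therefore a root of unity, and we may assume that they are equal. Tate's theorem then gives an $\OO_F$-linear isogeny. The prime-to-$p$ part of its kernel lifts to $A$, and we divide $A$ by it.
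\end{proof}

\begin{proof}[Proof of Theorem A]
The right hand side of the formula does not depend on the choices of $A$, $\gamma$ and the $\omega_\tau$, so we take $A$ as in Lemma \ref{tate}. The group $A[v^\infty]$ is a lift of $A_0[v^\infty]$ of type $\Sigma_v$. The class $\gamma$ gives elements $t_v$ of the rational Tate modules at $p$, and an element $b_0e$ away from $p$, with $b_0 \in \mathbb{A}^\times$. We normalize $s_\tau$ using $\omega_\tau$. We then have $\Omega_p^n=\prod_v s(t_v)^n$, and $\iota^*z_\tau=s_\tau$ on the infinitesimal neighborhoods of the Tate module.

Let $\chi$ be critical of type $\Sigma$. Its components satisfy $\chi_v(a)=a^{-n}$ near $1$. Let $h_v$, $\phi_v$, $\Phi_{v,j}$ and $u_v$ be as in \S\ref{secerl}. Theorem \ref{erl} gives
\begin{equation}
\label{stepone}
\zz_\chi(\exp x) = \pm\chi\Big(\prod_v u_v\Big) \cdot \frac{\det(x)}{\Omega_p^n} \cdot \sum_b \chi(b) \Big\langle \xi_{D_b}, \bigcup_v [\phi_v] \Big\rangle_U.
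\end{equation}

For $j \in \ZZ^r$, let $\Phi_j=\otimes_v \Phi_{v,j_v}$. The valuations identify $U/U_0$ with a subgroup of finite index of $\ZZ^r$, and $j \mapsto \Phi_j$ gives a $U$-equivariant map $\ZZ[\ZZ^r] \to \HH[1/p]$. By construction, $[\phi_v]$ is the image of a generator of $H^1(\ZZ,\ZZ[\ZZ])$. Hence $\bigcup_v [\phi_v]$ is the image of a generator of $H^r(\ZZ^r,\ZZ[\ZZ^r])$. Under Poincar\'e duality and Shapiro's lemma, we have
\[ H^r(U,\ZZ[\ZZ^r]) = H_{g-1}(U,\ZZ[\ZZ^r]) = \bigoplus\nolimits_{j \in \ZZ^r/U} H_{g-1}(U_0,\ZZ), \]
and the restriction of that generator is, up to sign, the sum of the fundamental classes. This shows that
\[ \Big\langle \xi_{D_b}, \bigcup_v [\phi_v] \Big\rangle_U = \pm\sum_{j \in \ZZ^r/U} \langle \xi_{D_b},\Phi_j \rangle_{U_0}. \]

Choose representatives $j$ whose coordinates are very negative. The restriction of $\prod_v h_v$ to the set of $(a_vt_v)$ with $\val_v(a_v)=j_v$ is then invariant under translation by $T_pA$. It comes from a function $f_j$ on $A[p^\infty]$ with values in $\Qbar$, and $\Phi_j=\iota^*\Phi_{f_j}$. We can now apply Lemma \ref{compare} and Proposition \ref{complex}.

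In the series of that proposition, the point $x+\lambda\gamma$ has order prime to $p$ only if $x$ is the $p$-part of $-\lambda\gamma$. It is then the class of $\lambda b_0$ in $\mathbb{A}/\widehat{\OO}$. Replace $\lambda$ by $-\lambda$, and write $\lambda'$ for the image of $\lambda$ in $\mathbb{A}^\times$. We have $\lambda^n \prod_v h_v(\lambda t_v)=\prod_v \chi_v(\lambda)^{-1}=\chi(\lambda')$. Hence
\[ \langle \xi_{D_b},\Phi_j \rangle_{U_0} = \pm(-1)^{|n|} \Omega_\infty^n \sum_\lambda \Psi(bb_0\lambda')\chi(\lambda') |\Nm\lambda|^{-s} \Big|_{s=0}, \]
where $\lambda$ runs through the elements of $F^\times/U_0$ whose valuations above $p$ are $j$. In this sum, $|\Nm\lambda|$ is a constant multiple of the norm of the ideal generated by $bb_0\lambda'$. We can use that norm instead without changing the value at $s=0$.

As $b$, $j$ and $\lambda$ vary, $y=bb_0\lambda'$ runs once through $\mathbb{A}^\times/J$. The classes $y$ that lie in $1+\frf\widehat{\OO}$ correspond to the integral ideals prime to $p\frf$. The sum over $b$ in \eqref{stepone} is therefore
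\[ \pm(-1)^{|n|} \chi(b_0)^{-1} \big(1-\Nm\frc \cdot \chi(\frc)\big) \Omega_\infty^n L_{p\frf}(\chi,0). \]
This is the formula of the theorem, with $u=b_0^{-1}\prod_v u_v$.
\end{proof}

\section{Non-vanishing of central values}

Assume now that $p$ is odd and unramified in $F$. Let $\chi$ be critical of type $\Sigma$ and unramified above $p$, and take $\frf$ divisible by its conductor. Let $\Gamma=\Gal(F(\mu_{p^\infty})/F)=\Zp^\times$. The cyclotomic character $\chi_{\mathrm{cyc}}$ corresponds to the Hecke character $\Nm^{-1}$. Let $d_0$ be the least common multiple of the degrees $[F_v:\Qp]$.

\begin{prop}
\label{signed}
For each $j \in \ZZ/d_0\ZZ$, there is a measure $\calL_j \in \OO_E\dcroc{\Gamma}$ with the following property. Let $i$ be an integer such that $\chi\Nm^{-i}$ is critical of type $\Sigma$. Let $\nu$ be a character of $\Gamma$ of conductor $p^m$, where $m \equiv j \bmod d_0$ and $m$ is large enough, and let $\chi'=\chi\Nm^{-i}\nu$. Then $\calL_j(\chi_{\mathrm{cyc}}^i\nu)=0$ if and only if $(1-\Nm\frc \cdot \chi'(\frc))L_{p\frf}(\chi',0)=0$.
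\end{prop}

\begin{proof}
Let $R=\OO_{E_0}\dcroc{\Gamma}$, and let $\theta$ be the product of $\chi$ and the tautological character. Fix $v$, and let $M$ be the cyclotomic $(\varphi,\Gamma)$-module of $\OO_{E_0}(\chi)$ over $F_v$, with its usual variable $X$. We use three facts.
\begin{enumerate}
\item The module $H^1(F_v,R(\theta))$ is finitely generated. Up to the involution of $R$, it is $M^{\psi=1}$, whose torsion submodule is $M^{\varphi=1}$ (see \cite{CC99} and \cite{Ber03}).
\item If $y \in M^{\psi=1}$ and $m$ is large, the dual exponential of the corresponding class over $F_v(\mu_{p^m})$ is $p^{-m}$ times the constant term of $\varphi^{-m}(y) \in F_v(\mu_{p^m})(\!(t)\!) \otimes \ddr$. The same holds for all Tate twists (Theorem II.6 of \cite{Ber03}).
\item Since $\chi$ is crystalline and $F_v$ is unramified, $M$ is generated by a finitely generated $(\OO_{F_v} \otimes \OO_{E_0})\dcroc{X}$-module $M^+$ that is stable under $\varphi$ (see \cite{Col99}).
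\end{enumerate}

The action of $\OO_{F_v} \otimes \OO_{E_0}$ gives a $\Gamma$-stable decomposition $M=\oplus_\tau M_\tau$, and $\varphi(M_{\tau\varphi}) \subset M_\tau$. Choose $a_\tau \neq 0$ in $M^+_{\tau\varphi}$, and let $b_\tau=(1+X)\varphi(Xa_\tau) \in M_\tau$. We have $\psi(b_\tau)=0$. The series $y_\tau=\sum_{l \geq 0}\varphi^l(b_\tau)$ converges to an element of $M^{\psi=1}$ such that $(1-\varphi)y_\tau=b_\tau$.

The $y_\tau$ are linearly independent over $R$. Indeed, suppose that $\sum_\tau \lambda_\tau y_\tau=0$. Applying $1-\varphi$, we get $\lambda_\tau b_\tau=0$ for all $\tau$, so that $\lambda_\tau y_\tau$ is torsion. If $\varepsilon$ is a primitive idempotent of $R$ with $\varepsilon\lambda_\tau \neq 0$, then $\varepsilon y_\tau$ is torsion as well, and so $\varepsilon b_\tau=0$. This is impossible, since the torsion subgroup of $\Gamma$ moves $b_\tau$ to distinct summands of $M^{\psi=0}=\oplus_{l=1}^{p-1}(1+X)^l\varphi(M)$. Now $R[1/p]$ is a product of principal ideal domains. It follows that the images $y_\tau(\chi')$ of the $y_\tau$ in $H^1(F_v,V_{\chi'})$ are linearly independent for all but finitely many $\chi'$.

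We have $\varphi^{-m}(y_\tau)=\varphi^{-m}(b_\tau)+\varphi^{-(m-1)}(y_\tau)$. The second term has coefficients in $F_v(\mu_{p^{m-1}})$, so it does not contribute to a character of conductor $p^m$. By (2), the dual exponential of $y_\tau(\chi')$ lies in the $\tau\varphi^m$-component of $\mathrm{Fil}^0\ddr(F_v,V_{\chi'})$. That component is zero if $\tau\varphi^m \in \Sigma_v$, and then $y_\tau(\chi') \in H^1_g(F_v,V_{\chi'})$.

Since $\nu$ is ramified, neither $V_{\chi'}$ nor its Tate dual has a nonzero crystalline period. Hence $\exp$ is an isomorphism from $\ddr/\mathrm{Fil}^0$ to $H^1_g$ (\S 3 of \cite{BK90}), and both have dimension $g_v$. For large $m \equiv j \bmod d_0$, the classes $y_{\sigma\varphi^{-j}}(\chi')$ with $\sigma \in \Sigma_v$ are therefore the exponentials of a basis of $\ddr/\mathrm{Fil}^0$.

Let $\calL_j$ be the value of $\zz_\theta$ on the family of the $y_{\sigma\varphi^{-j}}$, for all $v$ and all $\sigma \in \Sigma_v$. We have shown that $\calL_j(\chi_{\mathrm{cyc}}^i\nu)=\zz_{\chi'}(\exp x)$ for some $x$ with $\det(x) \neq 0$. The claim now results from Theorem A.
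\end{proof}

\begin{rema}
The $\calL_j$ are analogues of Pollack's plus and minus $L$-functions \cite{Pol03}. Compare the proof with the construction of Coleman maps in \cite{LLZ10}. Proposition \ref{signed} also applies to the Hecke characters of abelian varieties, which Theorem B excludes. For those, it shows that once the tame part of $\nu$ and the class of $m$ modulo $d_0$ are fixed, the central value vanishes either for finitely many $\nu$ or for all but finitely many.
\end{rema}

\begin{proof}[Proof of Theorem B]
The hypotheses imply that $\chi$ and $\chi\Nm^{-1}$ are critical of the same type. If $\chi'=\chi\Nm^{-1}\nu$, then $|\chi'(\mathfrak{b})|=\Nm\mathfrak{b}^{-3/2}$ for all ideals $\mathfrak{b}$ prime to $p\frf$. Hence $\Nm\frc \cdot \chi'(\frc) \neq 1$, and $L_{p\frf}(\chi',0)$ is an absolutely convergent Euler product, so it is nonzero. By Proposition \ref{signed} with $i=1$, each of the $p-1$ components of each $\calL_j$ is nonzero. By the Weierstrass preparation theorem, the $\calL_j$ have only finitely many zeroes. Proposition \ref{signed} with $i=0$ now shows that $L(\chi\nu,0) \neq 0$ for all but finitely many $\nu$.
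\end{proof}

\end{document}
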